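# Distributed Convex Optimization with $d^{7/5}$ Bits per Node, at Any Condition Number

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many bits $n$ nodes must exchange with a coordinator to minimize the average of their convex functions on $\mathbb R^d$ to high accuracy. Known protocols that avoid a polynomial dependence on the condition number spend about $d^2$ bits per node in general, and $d^{3/2}$ for linear programs. We give a randomized protocol that uses $\tilde O(nd^{7/5}+d^{O(1)})$ bits for arbitrary Lipschitz convex functions. It converges globally, needs neither smoothness nor strong convexity, and depends polylogarithmically on the accuracy. Almost every node evaluates its function only inside one subspace of dimension $\tilde O(d^{2/5})$, where points are cheap to describe. We also prove that no method based on local queries can reduce this dimension below $\Omega(d^{1/3})$.

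## 1 Introduction

When data is spread over many machines, the cost of optimization is often dominated by the bits they exchange. We consider the problem
$$\min_{x}\ f(x):=\frac1n\sum_{i=1}^n f_i(x),$$
where node $i$ holds a convex function $f_i$ on $\mathbb R^d$ and communicates only with a coordinator.

The study of its bit complexity goes back to Tsitsiklis and Luo (1987). At polynomially small error, $\Omega(nd)$ bits are necessary even with randomization (Alistarh and Korhonen, 2020). Quantized gradient descent uses $\tilde O(nd\kappa)$ bits, where $\kappa$ is the condition number. Alimisis, Davies and Alistarh (2021) showed that a quantized Newton method reduces the dependence on $\kappa$ to a logarithm, at a cost of $\tilde O(nd^2)$ bits. Their method requires a Lipschitz Hessian and a starting point near the optimum. They asked whether the factor $d^2$ can be reduced and whether $\kappa$ can be removed entirely.

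Since then, Ghadiri et al. (2024) have obtained $\tilde O(nd+d^2)$ bits for least squares and $\tilde O(nd^{3/2}+d^2)$ bits for polynomially conditioned linear programs. The exponent $3/2$ is a natural barrier: an interior-point method takes about $\sqrt d$ steps, and each step exchanges a vector with every node.

**Contribution.** We go below this barrier for all convex functions. If the $f_i$ are $G$-Lipschitz on a ball of radius $D$, our protocol finds an $\epsilon$-minimizer on that ball using
$$\tilde O\big(nd^{7/5}+d^{c}\big)\ \text{bits in total}.$$
Here $c$ is an absolute constant, and $\tilde O$ hides powers of $\log(ndGD/\epsilon)$. No condition number appears, even inside a logarithm. For large $n$, the cost per node falls from $d^2$ to $d^{7/5}$ in general, and from $d^{3/2}$ to $d^{7/5}$ for linear programs.

The idea is as follows. A sample of $d^{O(1)}$ nodes represents all but a few of the nodes, and the difficulty is to find those few. The coordinator keeps a convex body containing the minimizer. It repeatedly moves its iterate a fraction $\theta$ of the way to a center of that body, and tests the new point at every node.

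A test does not require sending the point. Once a node holds $t$ suitable random vectors, $t$ coefficients suffice to test any point within local distance about $\sqrt t$ of a known one. We construct a center whose total movement in the local norm is $\tilde O(d)$. A typical node therefore receives about
$$t+\frac1\theta+\frac{\theta d}{\sqrt t}$$
full vectors, which is $O(d^{2/5})$ for $t=1/\theta=d^{2/5}$.

We complement this with a lower bound. Any method that accesses the $f_i$ through values and derivatives must query an average node at $\Omega(d^{1/3})$ linearly independent points.

The results have three limitations:

- The constant $c$ is large, so the improvement requires $n$ to exceed a fixed power of $d$.
- As usual in communication complexity, local computation is free.
- The lower bound concerns the dimension of the queries. It is not a bound on bits for unrestricted protocols.

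**Related Work.** Cutting-plane methods use $\tilde O(nd^2)$ bits for general convex functions; see Tsitsiklis and Luo (1987) for two nodes. Accelerated variance reduction needs $\tilde O(n+\sqrt{n\kappa})$ gradients (Allen-Zhu, 2017), so the case of interest here is $\kappa\gg n$, or nonsmooth problems at high accuracy. Islamov et al. (2021) and Safaryan et al. (2021) learn Hessians with cheap rounds and obtain local rates independent of $\kappa$. Vempala et al. (2020) study regression and linear programming in the coordinator model. The closest work is that of Ghadiri et al. (2024), whose linear programming bound builds on the interior-point method of Lee and Sidford (2014).

Several of our ingredients come from elsewhere. Sampling nodes and then searching for violators follows Clarkson (1995). Subtracting tangent planes before sampling is variance reduction (Johnson and Zhang, 2013). The averaging step resembles that of Frank and Wolfe (1956), and reconstruction from Gaussian directions is familiar from gradient-free methods (Nesterov and Spokoiny, 2017).

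Our movement bound adapts the Steiner-point argument of Bubeck et al. (2020) to the tilted measures behind the entropic barrier (Bubeck and Eldan, 2015). The main geometric inputs are theorems of Milman (2015) and Bizeul and Klartag (2025).

## 2 Preliminaries

**Distributed Setting.** Each node has a private channel to the coordinator. We count every bit in both directions, so sending a message to all nodes costs $n$ times its length.

After rescaling, we minimize over the Euclidean unit ball $B$, each $f_i$ is convex and $1$-Lipschitz, and $f_i(0)=0$. Each $f_i$ is extended to a convex $1$-Lipschitz function on $\mathbb R^d$. Fix a minimizer $x^*\in B$ and put $f^*=f(x^*)$. We assume $d\ge2$ and $\epsilon\le1/2$.

Set
$$L=\max\{L_0,\lceil\log(nd/\epsilon)\rceil\},\qquad W=dL^6,$$
where $L_0$ is a large absolute integer. An event holds *with high probability* (w.h.p.) if it fails with probability $e^{-\Omega(L^2)}$. We take union bounds over $e^{O(L)}$ such events without comment.

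**Gaussian Estimates.** Throughout, $g$ is a standard Gaussian vector. For a convex body $K$, write $h_K$ for its support function and $w(K)=\mathbb E\,h_K(g)$ for its Gaussian width. If $0$ is interior to $K$, its gauge is $\|v\|_K=\inf\{a>0:v\in aK\}$. For an invertible matrix $S$, write $\|v\|_S=|S^{-1}v|$.

We use two standard facts.

- **(G1)** The expectation of a convex function of a centered Gaussian is monotone in the covariance.
- **(G2)** A nonnegative sublinear function $N$ with $\mathbb E N(g)\le a$ is $\sqrt{2\pi}\,a$-Lipschitz. For any centered Gaussian $\zeta$ with covariance at most $2I$, we have $N(\zeta)\le La/2$ w.h.p.

The first part of (G2) holds because $N\ge\max\{\langle v,\cdot\rangle,0\}$ for every subgradient $v$ of $N$. The second part is Gaussian concentration.

**Proposition 1.** *Let $X$ be a log-concave random vector in $\mathbb R^d$ with mean $0$ and covariance $I$.*

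1. *(Bizeul and Klartag, 2025, Theorem 1.5 and Corollary 1.6.) Every gauge, symmetric or not, satisfies $\mathbb E\|g\|\le O(\log d)\,\mathbb E\|X\|$.*
2. *(Milman, 2015, Theorem 1.2.) The body $Z_d$ with support function $(\mathbb E|\langle X,v\rangle|^d)^{1/d}$ satisfies $w(Z_d)=O(d\log^2d)$. By Borell's lemma, it also satisfies $Z_d\subseteq O(d)B$.*

**Oracles and Precision.** Call a convex body in $B$ *fat* if it contains a ball of radius $e^{-4L}$. The following combines the ellipsoid method (Grötschel et al., 1988) with log-concave sampling and rounding (Lovász and Vempala, 2006).

**Proposition 2.** *Let $\Phi$ be convex and $3$-Lipschitz, with $K=\{\Phi\le0\}\subseteq B$. Each of the following takes $(dL)^{O(1)}$ evaluations of $\Phi$, at $L^{O(1)}$ bits of precision.*

1. *Minimizing $\Phi$ over $B$ to accuracy $e^{-O(L)}$.*
2. *Estimating the mean $b$ and covariance $\Sigma$ of the density proportional to $e^{\ell}\mathbf 1_K$. Here $\ell$ is a given linear function that varies by at most $d$ on $K$, and a point with $\Phi\le-e^{-O(L)}$ is given. W.h.p. the estimates satisfy*
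$$|\Sigma^{-1/2}(\hat b-b)|\le\frac1{10W},\qquad \tfrac12\Sigma\preceq\hat\Sigma\preceq2\Sigma. \tag{1}$$

All transmitted numbers are rounded to $L^{O(1)}$ bits, so a vector costs $\tilde O(d)$ bits. We describe the protocol with exact numbers and treat rounding in Appendix C.

## 3 Centers That Move Slowly

We begin with the geometry, which involves no communication. Fix a convex body $C\subseteq B$. Later, $C$ will be the region where most nodes behave typically, and $K\subseteq C$ will contain the minimizer. We need Gaussian noise that stays inside $C$ but is not too small compared with $K$.

**Definition.** A *frame for $K$* is a point $b\in\operatorname{int}C$ together with an invertible matrix $S$ such that
$$\mathbb E\|Sg\|_{C-b}\le1/L,\qquad w(S^{-1}K)\le W,\qquad S^{-1}(K-b)\subseteq WB.$$

A frame for $K$ remains a frame when $K$ shrinks. Frames arise from mildly tilted measures.

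**Lemma 3.** *Let $K\subseteq C$, and let $\ell$ be a linear function that varies by at most $d$ on $K$. Suppose $\hat b,\hat\Sigma$ satisfy (1) for the density proportional to $e^\ell\mathbf 1_K$. Then $(\hat b,L^{-3}\hat\Sigma^{1/2})$ is a frame for $K$. Moreover, $\hat b+(\hat b-v)/W\in K$ for every $v\in K$.*

Our iterates will be averages of many such points. Their frames can be averaged without any loss in width.

**Lemma 4.** *Let $(b_j,S_j)$ be $e^{O(L)}$ frames for $K$, and let $y=\sum_j\omega_jb_j$ with positive weights summing to $1$. There is an invertible matrix $S$, depending only on the $S_j$ and $\omega_j$, such that:*

1. *for any centered Gaussian $\zeta$ with covariance at most $2I$, we have $y+2S\zeta\in C$ w.h.p.;*
2. *$w(S^{-1}K)\le W$ and $S^{-1}(K-y)\subseteq dW\,B$.*

Given $S$, let $\mu_{K,g}$ have density proportional to $\exp(L^{-7}\langle g,S^{-1}x\rangle)$ on $K$. Define the *smoothed center*
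$$\operatorname{cen}(K)=\mathbb E_g\big[\text{mean of }\mu_{K,g}\big].$$
Like the centroid, it comes with frames. Like the Steiner point, it moves little as $K$ shrinks.

**Lemma 5.** *Let $K_0\supseteq\dots\supseteq K_N$ be fat, with $w(S^{-1}K_0)\le W$. W.h.p. over $g$, the exponent defining $\mu_{K_k,g}$ varies by at most $d$ on $K_k$. Furthermore,*
$$\sum_{k<N}\|\operatorname{cen}(K_{k+1})-\operatorname{cen}(K_k)\|_S\le dL^{10}+N.$$

The three lemmas are proved in Appendix A.

## 4 Optimization with Sketched Probes

Every node starts out *passive* and may become *active*, permanently. The coordinator queries active nodes freely, so they must remain rare. Let $P$ be the current set of passive nodes.

Each $i\in P$ has uploaded a tangent plane $\ell_i\le f_i$. Its *residual* $r_i=f_i-\ell_i$ is nonnegative, convex and $2$-Lipschitz. The protocol runs in stages, each of which halves the parameter $\Gamma$ in the invariant
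$$\frac1n\sum_{i\in P}r_i(x^*)\le\Gamma. \tag{2}$$

### 4.1 Algorithm Description

The description has four parts: the stages (A), a descent towards a target value (B), a probe that finds exceptional nodes (C), and an update of the coordinator's model (D). The parameters are
$$T=\lceil10d^{2/5}\rceil,\qquad\theta=\frac1{2T},\qquad t=\lceil d^{2/5}L^2\rceil,\qquad q=\lceil dL^2/\delta\rceil,$$
where $\delta=(dL)^{-O(1)}$ is fixed in Appendix C. All samples of nodes are uniform, with replacement.

---

**(A) Stages**

1. Every node uploads a tangent plane at $0$. Set $\Gamma=2$.
2. Set $\tau=300Lq\Gamma$ and $\eta=\theta\Gamma/(20(W+1))$. Sample $q$ nodes, and call the passive ones among them *guards*. Let
$$C=\{x\in B:\ r_i(x)\le\tau\text{ for every guard }i\}.$$
3. Bisect the interval $[\lambda_-,\lambda_+]=[-2,2]$ until its length is at most $\eta$. At each midpoint $\lambda$, run a descent. Set $\lambda_-=\lambda$ if it fails and $\lambda_+=\lambda$ otherwise. Then run a final descent with $\lambda=\lambda_++4\eta$, obtaining a point $y$.
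4. If $\Gamma\le\epsilon$, output $y$. Otherwise send $y$ to the passive nodes, which replace $\ell_i$ by a tangent plane at $y$ and upload it. Halve $\Gamma$ and return to item 2.

**(B) Descent to Level $\lambda$**

5. Set $\Phi(x)=\max\{|x|-1,\ \max_{\text{guards}}(r_i(x)-\tau)\}$. Throughout, $K=\{\Phi\le0\}$. Now and after every change of $\Phi$, minimize $\Phi$ to accuracy $\eta/16$. The descent *fails* if the value found exceeds $-\eta/8$.
6. Compute a frame from the uniform measure on $K$ by Lemma 3, and let $y$ be its point. From now on, $y$ is stored as a weighted average of frame points.
7. Run $L^2$ *epochs* and return $y$. An epoch begins as follows.
   - Compute $S$ for the current average $y$ by Lemma 4.
   - Draw $L^2$ independent standard Gaussian *sketches* $(A,g_0)\in\mathbb R^{d\times t}\times\mathbb R^d$. Send each $SA$ and $Sg_0$ to the passive nodes.
   - Probe $y$, then update. Every update produces a point $x\in K$.
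8. The epoch continues with $T$ *steps*. A step sets $p=(1-\theta)y+\theta x$ and repeats the following.
   - Probe $p$, then update. Let $p'=(1-\theta)y+\theta x$ for the new $x$.
   - If $\|p'-p\|_S\le1/2$, set $y=p'$ and end the step. Otherwise set $p=p'$.

**(C) Probing a Point $p$**

9. The passive nodes hold an *anchor* $a$. At the first probe of an epoch or step, and whenever $\|p-a\|_S>\sqrt t/2$, set $a=p$ and send it to them.
10. Let $\Delta=S^{-1}(p-a)$. For each sketch, send the $t$ coefficients
$$u=|\Delta|^2\,\frac{A^\top\Delta}{|A^\top\Delta|^2}\qquad(u=0\text{ if }\Delta=0).$$
Each passive node forms the *test point* $z=a+SAu+Sg_0$. It raises an *alarm* if $r_i(z)>5\tau/2$ for some sketch.
11. Send $p$ and $S$ to each node that raised an alarm. It becomes active if and only if
$$\max_{\|v-p\|_S\le1}r_i(v)>3\tau. \tag{3}$$

**(D) Updating the Model**

12. For $i\in P$, let $\varphi_i(x)=\inf_v\{r_i(v)+8\tau\|x-v\|_S\}$. The *model* is
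$$M=\frac1n\sum_{i\notin P}f_i+\frac1n\sum_{i\in P}\ell_i+\frac1n\sum_{i\in P}\varphi_i.$$
Sample $m=\lceil(\tau dW/\eta)^2dL^3\rceil$ fresh nodes and send them $S$. Form $\hat M$ by replacing the last term of $M$ with the sample mean of $\mathbf 1[i\in P]\varphi_i$. Replace $\Phi$ by $\max\{\Phi,\hat M-\lambda\}$.
13. Draw $dW^2L^2$ independent Gaussians $g$. For each, compute a frame from $\mu_{K,g}$ by Lemma 3. Let $x$ be the average of these frame points.

---

The coordinator performs items 5, 6 and 13 using Proposition 2. To evaluate $\Phi$, it contacts only active and sampled nodes. The function $\Phi$ is $3$-Lipschitz, so until a descent fails, $K$ contains a ball of radius $\eta/24$ and is fat.

The check in item 11 is what allows a sketch to be reused. An epoch may contain many more than $t$ probes, and they are chosen adaptively. However, condition (3) does not involve the sketches. As long as no node satisfying (3) is missed, the probed points are those of a process independent of the sketches.

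> **Theorem 6.** *There is an absolute constant $c$ with the following property. For all convex $G$-Lipschitz functions $f_1,\dots,f_n$ on a ball of radius $D$ in $\mathbb R^d$, the protocol outputs, with probability at least $9/10$, a point $y$ of the ball with $f(y)\le f^*+\epsilon$. It communicates at most*
> $$\big(nd^{7/5}+d^c\big)\cdot\log^{O(1)}\frac{ndGD}{\epsilon}$$
> *bits in total.*

The proof is in Appendices B and C. The theorem covers both settings mentioned in the introduction.

**Corollary 7.** *Each of the following tasks can be solved with $\tilde O(nd^{7/5}+d^c)$ bits.*

1. *Finding an $\epsilon$-minimizer of $f$ over $\mathbb R^d$, when the $f_i$ are convex and $\gamma$-smooth, and $f$ and all $f_i$ have minimizers within distance $D$ of a known point. The hidden factor is a power of $\log(nd\gamma D^2/\epsilon)$.*
2. *Minimizing $\langle e,x\rangle$ over $B$, for a unit vector $e$, subject to any number of jointly feasible $1$-Lipschitz convex constraints held by the nodes. The objective error and all constraint violations are at most $\epsilon$. This includes linear programs in $d$ variables.*

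## 5 A Lower Bound on the Dimension of the Queries

Call an algorithm *local* if it learns about $f_i$ only by choosing a point and receiving the germ of $f_i$ there. This includes the value, all subgradients, and any derivatives that exist. Its *span cost* is $\sum_i\dim Y_i$, where $Y_i$ is the span of the points at which $f_i$ was queried. Communication is free in this model.

Our protocol has span cost $\tilde O(nd^{2/5}+d^{O(1)})$. Indeed, a node that is never sampled and never raises an alarm evaluates $f_i$ only in the span of the vectors it has received.

> **Theorem 8.** *Let $n$ and $d$ exceed an absolute constant. Every randomized local algorithm that solves the problem of Theorem 6 with $\epsilon=GD/(16nd^2)$ and success probability $2/3$ has worst-case span cost $\Omega(nd^{1/3})$.*

Consequently, a protocol that pays $\Omega(d)$ bits for each new query direction at a node needs $\Omega(nd^{4/3})$ bits. The proof, in Appendix D, combines a chain of constraints in the style of Nemirovski (1994) with pointer chasing (Nisan and Wigderson, 1993).

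## 6 Discussion

With many nodes, independence from the condition number costs at most $\tilde O(d^{7/5})$ bits per node, for every convex problem. This is less than the cost of sending one Hessian, and less than that of sending one vector per interior-point step.

We have not determined the optimal exponent. For the span cost per node, it lies between $1/3$ and $2/5$. For bits under unrestricted protocols, it lies between $1$ and $7/5$, and we know of no lower bound of the form $nd^{1+\Omega(1)}$ for large $n$ at polynomially small error.

It would also be valuable to reduce the additive term to $\tilde O(d^2)$, as is possible for least squares. This seems to require avoiding the random walks that the coordinator runs through the sampled nodes.

## References

- Alimisis, F., Davies, P., Alistarh, D. Communication-efficient distributed optimization with quantized preconditioners. ICML, 2021.
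- Alistarh, D., Korhonen, J. H. Towards tight communication lower bounds for distributed optimisation. arXiv:2010.08222, 2020.
- Allen-Zhu, Z. Katyusha: the first direct acceleration of stochastic gradient methods. STOC, 2017.
- Bizeul, P., Klartag, B. Distances between non-symmetric convex bodies: optimal bounds up to polylog. arXiv:2510.20511, 2025.
- Bubeck, S., Eldan, R. The entropic barrier: a simple and optimal universal self-concordant barrier. COLT, 2015.
- Bubeck, S., Klartag, B., Lee, Y. T., Li, Y., Sellke, M. Chasing nested convex bodies nearly optimally. SODA, 2020.
- Clarkson, K. L. Las Vegas algorithms for linear and integer programming when the dimension is small. J. ACM, 1995.
- Frank, M., Wolfe, P. An algorithm for quadratic programming. Naval Res. Logist. Quart., 1956.
- Ghadiri, M., Lee, Y. T., Padmanabhan, S., Swartworth, W., Woodruff, D. P., Ye, G. Improving the bit complexity of communication for distributed convex optimization. STOC, 2024.
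- Grötschel, M., Lovász, L., Schrijver, A. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
- Islamov, R., Qian, X., Richtárik, P. Distributed second order methods with fast rates and compressed communication. ICML, 2021.
- Johnson, R., Zhang, T. Accelerating stochastic gradient descent using predictive variance reduction. NeurIPS, 2013.
- Lee, Y. T., Sidford, A. Path finding methods for linear programming. FOCS, 2014.
- Lewis, D. R. Ellipsoids defined by Banach ideal norms. Mathematika, 1979.
- Lovász, L., Vempala, S. Fast algorithms for logconcave functions: sampling, rounding, integration and optimization. FOCS, 2006.
- Milman, E. On the mean-width of isotropic convex bodies and their associated $L_p$-centroid bodies. IMRN, 2015. arXiv:1402.0209.
- Nemirovski, A. On parallel complexity of nonsmooth convex optimization. J. Complexity, 1994.
- Nesterov, Y., Spokoiny, V. Random gradient-free minimization of convex functions. Found. Comput. Math., 2017.
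- Nisan, N., Wigderson, A. Rounds in communication complexity revisited. SIAM J. Comput., 1993.
- Safaryan, M., Islamov, R., Qian, X., Richtárik, P. FedNL: making Newton-type methods applicable to federated learning. Preprint, 2021.
- Tsitsiklis, J. N., Luo, Z.-Q. Communication complexity of convex optimization. J. Complexity, 1987.
- Vempala, S. S., Wang, R., Woodruff, D. P. The communication complexity of optimization. SODA, 2020.

# Appendix: Proofs

## A Frames and the Smoothed Center

**Proof of Lemma 3.** The claims are affine invariant and depend on $S=L^{-3}\hat\Sigma^{1/2}$ only through $SS^\top$. We may therefore assume that the tilted measure $\mu$ has mean $0$ and covariance $I$. Let $X\sim\mu$.

Since $\|X\|_K\le1$, Proposition 1 gives $\mathbb E\|g\|_K=O(L)$. By (G2), $K\supseteq\Omega(1/L)B$. In particular $2\hat b\in K$, so $K-\hat b\supseteq K/2$ by convexity. Using (G1),
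$$\mathbb E\|Sg\|_{C-\hat b}\le2\sqrt2\,L^{-3}\,\mathbb E\|g\|_K\le1/L.$$

Next fix a direction $v$, and let $x_0$ attain $h=\max_K|\langle v,\cdot\rangle|$. The set $\frac34x_0+\frac14K$ lies in $K$ and has volume $4^{-d}\operatorname{vol}K$. Its $\mu$-measure is thus at least $(4e)^{-d}$. On this set $|\langle v,x\rangle|\ge h/2$, so $h_{Z_d}(v)\ge h/(8e)$.

Hence $K\subseteq8eZ_d$. Proposition 1 now gives $w(K)=O(dL^2)$ and $K\subseteq O(d)B$. Since $\|S^{-1}\|\le\sqrt2L^3$, the other two frame conditions follow. Finally,
$$(\hat b-K)/W\subseteq O(L^{-6})B\subseteq K/2\subseteq K-\hat b.\qquad\square$$

**Proof of Lemma 4.** We use a determinant maximization in the manner of Lewis (1979). Among the matrices $\sum_j\omega_jS_jO_j$ with all $\|O_j\|\le1$, let $S$ have the largest determinant. This determinant is positive, because the $O_j$ can make every $S_jO_j$ positive definite.

By first-order optimality, $O_j$ maximizes $\operatorname{tr}(S^{-1}S_jO)$ over $\|O\|\le1$. As $S^{-1}S_j$ is invertible, $O_j$ is orthogonal and $R_j=S^{-1}S_jO_j$ is symmetric positive definite. Thus
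$$\sum_j\omega_jR_j=I,\qquad S^{-1}=R_jO_j^\top S_j^{-1}\quad\text{for every }j.$$

For the first claim, write $y+2S\zeta=\sum_j\omega_j(b_j+2S_jO_j\zeta)$. By (G2), each term lies in $C$ w.h.p.

For the width, put $K'=S^{-1}K$. Then $w(R_j^{-1}K')=w(S_j^{-1}K)\le W$. Since $R_j+R_j^{-1}\succeq2I$, the symmetric matrix $R=\sum_j\omega_jR_j^{-1}$ satisfies $R\succeq I$. By (G1) and convexity,
$$w(K')\le\mathbb E\,h_{K'}(Rg)\le\sum_j\omega_j\,w(R_j^{-1}K')\le W.$$

Finally, for $x\in K$,
$$|S^{-1}(x-y)|=\Big|\sum_j\omega_jR_jO_j^\top S_j^{-1}(x-b_j)\Big|\le W\sum_j\omega_j\operatorname{tr}R_j=dW.\qquad\square$$

**Proof of Lemma 5.** Change coordinates so that $S=I$, and put $\beta=L^{-7}=d/(LW)$. On $K_0$ the exponent varies by $o(g)=\beta h_{K_0-K_0}(g)$. This has mean at most $2d/L$, so $o(g)\le d$ w.h.p. by (G2).

Let $\Lambda_k(g)=\log\int_{K_k}e^{\beta\langle g,x\rangle}dx$. Its gradient is $\beta$ times the mean of $\mu_{K_k,g}$. Gaussian integration by parts gives
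$$\operatorname{cen}(K_k)=\beta^{-1}\,\mathbb E[g\,\Lambda_k(g)].$$
The differences $F_k=\Lambda_k-\Lambda_{k+1}$ are nonnegative. Fatness gives $\operatorname{vol}K_0/\operatorname{vol}K_N\le e^{4dL}$, so
$$\sum_kF_k(g)\le o(g)+4dL.$$
Hence $\sum_k\mathbb EF_k=O(dL)$, and $\mathbb EF_k^2=O(d^2L^2)$ for each $k$.

For a unit vector $v$, split the expectation according to whether $\langle v,g\rangle\le L$, and apply Cauchy–Schwarz to the tail:
$$\mathbb E[\langle v,g\rangle F_k]\le L\,\mathbb EF_k+O(dL)\,e^{-\Omega(L^2)}.$$
Therefore $|\operatorname{cen}(K_k)-\operatorname{cen}(K_{k+1})|\le L^8\,\mathbb EF_k+1$. Summing over $k$ proves the lemma. $\square$

## B Convergence

Here we analyze the *ideal protocol*, in which each probe activates exactly the passive nodes satisfying (3). Appendix C shows that the real protocol agrees with it w.h.p.

**Lemma 9.** *Suppose (2) holds at the start of a stage. With probability at least $1-1/(150L)$, every guard has $r_i(x^*)\le\tau/2$. W.h.p., every $x\in C$ has $r_i(x)>2\tau$ for at most $\delta n$ passive nodes.*

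*Proof.* By Markov's inequality, the first claim fails with probability at most $2q\Gamma/\tau=1/(150L)$.

For the second, take a $\tau/4$-net of $B$ of size $e^{O(dL)}$. Consider a net point at which more than $\delta n$ passive nodes have residual above $3\tau/2$. One of them is a guard, except with probability $e^{-\delta q}\le e^{-dL^2}$. So w.h.p. this holds for all such net points.

Now suppose more than $\delta n$ passive nodes have $r_i(x)>2\tau$. The net point nearest to $x$ is then of the above kind. Some guard therefore has $r_i(x)>\tau$, and $x\notin C$. $\square$

There are at most $3L$ stages, so the first event fails in some stage with probability at most $1/50$. From now on we assume that both conclusions hold.

**Lemma 10.** *The model built after probing $p$ has the following properties.*

1. *$M$ is convex and $M\le f$.*
2. *If $\|v-p\|_S\le1/2$, then $M(v)=f(v)$. For $i\in P$, every tangent plane of $r_i$ at such a point $v$ lies below $\varphi_i$.*
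3. *W.h.p., $|\hat M-M|\le\eta/2$ on the body $K$ as it stood before the update.*

*Proof.* As an infimal convolution, $\varphi_i$ is convex and $2$-Lipschitz, with $0\le\varphi_i\le r_i$. This gives the first claim.

A node that remains passive has $0\le r_i\le3\tau$ on the $S$-ball of radius $1/2$ around $v$. A tangent plane at $v$ is therefore $6\tau$-Lipschitz in $\|\cdot\|_S$. Being a minorant of $r_i$, it lies below $\varphi_i$. In particular $\varphi_i(v)=r_i(v)$, which gives the second claim.

Let $y_0$ be the iterate at the start of the epoch. It was probed, so $r_i(y_0)\le3\tau$ for $i\in P$. By Lemma 4, $\varphi_i\le3\tau+8\tau dW\le11\tau dW$ on $K$. By Hoeffding's inequality, the error at a fixed point of $K$ exceeds $\eta/4$ with probability $e^{-\Omega(dL^3)}$. Since $\hat M-M$ is $4$-Lipschitz, a union bound over an $\eta/16$-net of $K$ gives the third claim. $\square$

Below we use only $|\hat M-M|\le\eta$, which leaves room for rounding.

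**Lemma 11.** *If a descent does not fail, its last two iterates satisfy $f\le\lambda+2\eta$. If $\lambda\ge f^*+2\eta$, the descent does not fail, and $x^*\in K$ throughout.*

*Proof.* Suppose a step moves from $y$ to $y'=(1-\theta)y+\theta x$, and let $M$ be the latest model. Since $x\in K$, we have $M(x)\le\lambda+\eta$. The point $y'$ is within $S$-distance $1/2$ of the last probe. By Lemma 10,
$$f(y')=M(y')\le(1-\theta)f(y)+\theta(\lambda+\eta).$$
Initially $f(y)-\lambda\le3$. After $k\ge TL^2-1$ steps, therefore,
$$f(y)-\lambda-\eta\le3e^{1-L^2/2}\le\eta.$$

Now let $\lambda\ge f^*+2\eta$. By Lemma 9, every guard term of $\Phi$ is at most $-\tau/2\le-\eta$ at $x^*$. If $x^*\in K$ before an update, then $\hat M(x^*)-\lambda\le f^*+\eta-\lambda\le-\eta$. By induction, $x^*\in K$ throughout, and all terms of $\Phi$ other than $|x|-1$ are at most $-\eta$ at $x^*$.

It follows that $\Phi((1-\eta/4)x^*)\le-\eta/4$, so the check in item 5 passes. $\square$

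**Lemma 12.** *A stage ends with $f(y)\le f^*+9\eta$. The new residuals satisfy (2) with $0.45\,\Gamma$ in place of $\Gamma$.*

*Proof.* By Lemma 11, bisection maintains $\lambda_--2\eta<f^*\le\lambda_++2\eta$. The final level thus satisfies $f^*+2\eta\le\lambda\le f^*+7\eta$. The final descent succeeds, and its last two iterates $y^-$ and $y$ have value at most $f^*+9\eta$.

Write $y=(1-\theta)y^-+\theta x$. Since $x^*\in K$, the last claim of Lemma 3, averaged over the frame points forming $x$, gives $x'=x+(x-x^*)/W\in K$. With $\alpha=\theta/(W+1)$,
$$y=(1-\theta)y^-+(\theta-\alpha)x'+\alpha x^*.$$

Let $\ell_i'$ be the new tangent planes, and put
$$M'=\frac1n\sum_{i\notin P}f_i+\frac1n\sum_{i\in P}\ell_i'.$$
By Lemma 10, $M'\le M\le f$ for the last model $M$. So $M'$ is at most $f^*+9\eta$ at both $y^-$ and $x'$. Also $M'(y)=f(y)\ge f^*$. Convexity gives
$$f^*\le(1-\alpha)(f^*+9\eta)+\alpha M'(x^*).$$
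Therefore
$$\frac1n\sum_{i\in P}(f_i-\ell_i')(x^*)=f^*-M'(x^*)\le\frac{9\eta}\alpha=0.45\,\Gamma.\qquad\square$$

Invariant (2) holds initially, because $r_i(0)=0$ and $r_i$ is $2$-Lipschitz. By Lemma 12 it holds in every stage. In the last stage $9\eta\le\Gamma\le\epsilon$, so the output is an $\epsilon$-minimizer.

## C Communication

**Lemma 13.** *W.h.p., an epoch of the ideal protocol has $\tilde O(d^{3/5})$ probes and $\tilde O(d^{2/5})$ anchors.*

*Proof.* Since $w(S^{-1}K)\le W$, the body $K$ has $S$-diameter at most $\sqrt{2\pi}\,W\le3W$. By (1), each frame point in item 13 is then within $S$-distance $0.3$ of the mean it estimates. Hoeffding's inequality, applied in each coordinate, gives $\|x-\operatorname{cen}(K)\|_S\le1$ w.h.p.

By Lemma 5, $x$ moves a total $S$-distance of at most $dL^{10}+3N$ over the first $N$ probes. Within a step, every probe except the last is followed by a move of $x$ longer than $1/(2\theta)$. Hence
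$$N\le T+2+2\theta(dL^{10}+3N).$$
Since $\theta\le1/20$, this gives $N=\tilde O(d^{3/5})$.

Thus $x$ moves $\tilde O(d)$ in total, and within steps $p$ moves $\tilde O(\theta d)$ in total. The number of anchors is at most $T+1+\tilde O(\theta d/\sqrt t)=\tilde O(d^{2/5})$. $\square$

**Lemma 14.** *W.h.p., the real protocol agrees with the ideal one, and every test point causes at most $\delta n$ alarms.*

*Proof.* Fix all randomness other than the sketches. This fixes the ideal run, including every triple $(p,a,S)$. Consider one of its probes and one sketch.

Suppose $\Delta\ne0$, and let $e=\Delta/|\Delta|$. Then
$$Au=\Delta+|\Delta|\,(I-ee^\top)A\,\frac{A^\top e}{|A^\top e|^2}.$$
The matrix $(I-ee^\top)A$ is independent of $A^\top e$. Given $A^\top e$, the second term is therefore a centered Gaussian with covariance
$$\frac{|\Delta|^2}{|A^\top e|^2}\,(I-ee^\top).$$
W.h.p. $|A^\top e|^2\ge t/4\ge|\Delta|^2$. Hence $z=p+S\zeta$, where $\zeta$ is conditionally a centered Gaussian with covariance between $I$ and $2I$. This also holds when $\Delta=0$.

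*Few alarms.* Let $y_0$ be the iterate at the start of the epoch. Then $p=\omega y_0+(1-\omega)v$ for some $v\in C$ and $\omega\ge(1-\theta)^T\ge1/2$. By Lemma 4, $y_0+2S\zeta\in C$ w.h.p. Then $y_0+S\zeta/\omega\in C$, and so $z\in C$. By Lemma 9, $z$ causes at most $\delta n$ alarms.

*No missed nodes.* Suppose $r_i(p+Sv)>3\tau$ for some $|v|\le1$. Let $\xi$ be a subgradient of $r_i(p+S\,\cdot)$ at $v$. Then $r_i(z)>3\tau$ whenever $\langle\xi,\zeta\rangle\ge|\xi|$. This has probability at least $0.15$. Over the $L^2$ independent sketches, node $i$ raises an alarm w.h.p.

Take a union bound over all nodes and all probes of the ideal run. Item 11 never activates a node that fails (3), so the two runs agree by induction. $\square$

**Proof of Theorem 6.** Correctness follows from Appendix B and Lemma 14. The failure probability is at most $1/50+e^{-\Omega(L^2)}\le1/10$.

There are $O(L)$ stages, $O(L)$ descents per stage, and $L^2$ epochs per descent. By Lemma 13, the routine traffic of a passive node is as follows.

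| Messages | Number | Bits each |
|---|---|---|
| Sketch vectors | $\tilde O(d^{2/5})$ | $\tilde O(d)$ |
| Anchors | $\tilde O(d^{2/5})$ | $\tilde O(d)$ |
| Coefficients and replies | $\tilde O(d^{3/5})$ | $\tilde O(d^{2/5})$ |
| Stage outputs and tangent planes | $O(L)$ | $\tilde O(d)$ |

Over all nodes this is $\tilde O(nd^{7/5})$ bits.

Let $Q=(dL)^{O(1)}$ bound the total number of test points, updates and evaluations of $\Phi$. By Proposition 2 and Lemma 13, $Q$ can be chosen independently of $\delta$, $q$ and $m$. We now fix
$$\delta=(Qd)^{-2}.$$

There are at most $Q\delta n$ alarms. Each costs $\tilde O(d^2)$ bits in item 11, and at most $\tilde O(Qd)$ further bits if the node becomes active. Together these cost $\tilde O(n)$ bits.

Finally, $q$ and $\tau/\eta$ are $(dL)^{O(1)}$, and hence so is $m$. Only $(dL)^{O(1)}$ samples are ever drawn, and each costs $\tilde O(d^2+Qd)$ bits. This is the additive term. Aborting when the budget is exceeded makes the bound hold on every run. $\square$

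**Rounding.** We have $\|S\|\le\max_j\|S_j\|\le1$. Since the fat body $K$ lies in $y_0+dW\cdot SB$, the least singular value of $S$ is at least $e^{-O(L)}$. W.h.p. all transmitted numbers have magnitude $e^{O(L)}$. Rounding to $L^{O(1)}$ bits therefore makes all errors below $e^{-L^2}$, in both the Euclidean norm and the $S$-norm. Outside Proposition 2, these errors enter in four places.

- *Test points.* The alarm threshold $5\tau/2$ has a margin of $\tau/2$ on each side.
- *The rounded $p$ and $S$.* A node satisfying (3) exceeds $3\tau$ within $S$-distance $1.1$ of $p$, so each sketch still detects it with constant probability. A node that stays passive is at most $3\tau$ within distance $0.95$. The slope bound in Lemma 10 becomes $7\tau$, still below $8\tau$.
- *Uploaded planes.* Their error fits in the unused $\eta/2$ of Lemma 10.
- *Tangents at the rounded $y$.* Their error fits between $0.45\,\Gamma$ and $\Gamma/2$ in Lemma 12.

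Rounding is deterministic, so the ideal run remains independent of the sketches.

**Proof of Corollary 7.** In the first case, each $f_i$ is $2\gamma D$-Lipschitz on the ball of radius $D$ around the known point, and that ball contains a minimizer of $f$.

In the second case, let $v_i(x)\ge0$ be the largest violation of a constraint of node $i$. Apply Theorem 6 to $f_i(x)=\langle e,x\rangle+(3n/\epsilon)v_i(x)$. The output satisfies
$$\langle e,y\rangle+\frac3\epsilon\sum_iv_i(y)\le\mathrm{OPT}+\epsilon.$$
Thus $\langle e,y\rangle\le\mathrm{OPT}+\epsilon$ and $\sum_iv_i(y)\le\epsilon(2+\epsilon)/3\le\epsilon$. $\square$

## D Proof of Theorem 8

**The instance.** Let $H=\lfloor(d/2)^{1/3}\rfloor$. Arrange $(H+1)H^2\le d$ of the coordinates, called *vertices*, in layers $0,\dots,H$ of size $H^2$. Fix a source vertex in layer $0$. Let $\Pi$ be the set of vectors that are probability distributions on every layer and equal $1$ at the source. Let $\rho(x)$ be the $\ell_1$-distance from $x$ to $\Pi$.

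Join consecutive layers by independent uniform perfect matchings, and write $v^+$ for the successor of $v$. Give each vertex outside the last layer an independent uniform *owner* among the nodes. Define
$$\psi_v(x)=x_v-x_{v^+}-\frac1{8H},\qquad f_i=\max\Big\{2\rho,\ \max_{v\text{ owned by }i}\psi_v\Big\}.$$
These functions are convex and nonnegative. We may take $G=2\sqrt d$ and $D=\sqrt d$, so that $\epsilon\le1/(8Hn)$. The indicator of the path from the source shows that $f^*=0$.

If $f(x)\le\epsilon$, then every $f_i(x)\le1/(8H)$. So $x$ is at least $15/16$ at the source, and it drops by at most $1/(4H)$ along each link. It is therefore at least $1/2$ at the endpoint of the path. Its last layer has $\ell_1$-norm at most $2$, so a correct output identifies the endpoint up to four candidates.

It suffices to show that a deterministic algorithm with span cost at most $c_0nH$, where $c_0=10^{-4}$, does this with probability less than $2/3$. We assume $n\ge1/c_0$.

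**What a subspace reveals.** The function $\psi_v$ affects the germ of $f_i$ at $x$ only if $\psi_v(x)\ge2\rho(x)$. We always have $-x_{v^+}\le\rho(x)$ and $x_v-x_{v^+}\le1+\rho(x)$. So this condition forces $x_v\ge1/(8H)$ and $\rho(x)\le1$. In particular, $v$ carries at least a $1/(16H)$ fraction of the nonzero $\ell_1$-mass of its layer.

Say that $v$ is *exposed at $i$* if $Y_i$ contains a vector with this last property. At most $16H\dim Y_i$ vertices per layer are exposed at $i$. To see this, take an Auerbach basis $e_1,\dots,e_k$ of the projection of $Y_i$ onto the layer, in the $\ell_1$-norm. Every $x$ in the projection satisfies $|x_v|\le\|x\|_1\sum_j|e_j(v)|$, and $\sum_v\sum_j|e_j(v)|=k$.

We now strengthen the algorithm. A *move* enlarges one $Y_i$ by one dimension. For each newly exposed vertex $v$ in turn, the algorithm learns whether $i$ owns $v$. If so, it learns $v^+$, and we call $v$ *found*. This information determines all answers to its queries.

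Given the history, the owner of an unfound vertex is uniform among the nodes where it is not yet exposed. The matchings are independent and uniform subject to the found links.

**Few vertices are found.** There are at most $c_0nH$ moves, and at most $16c_0nH^2$ exposures per layer. Call a vertex *heavy* once it is exposed at $n/4$ nodes or more, and *light* before that. Each layer has at most $64c_0H^2$ heavy vertices.

An exposure of a vertex with fewer than $n/2$ earlier exposures finds it with probability at most $2/n$. By a Chernoff bound, with probability $1-o(1)$ as $d\to\infty$, every layer has at most $128c_0H^2$ found vertices. If this bound is ever exceeded, we stop and concede success.

**The path advances slowly.** The *head* is the last vertex of the known path from the source. When the head is found, its successor is uniform among the vertices of the next layer with no known predecessor. There are at least $H^2/2$ of these. The path then jumps along the chain of previously found links starting at that successor.

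The expected length of this jump is at most $2/H^2$ times the number of found links whose chain starts in the arrival layer. Each link is counted in this way at most once: the starting layer of its chain can only decrease, while arrival layers increase. The expected total length of all jumps is thus at most $256c_0H$.

A vertex can be heavy on becoming the head in two ways. It may follow a jump of positive length, which happens at most $256c_0H$ times in expectation. Or the random successor may itself be heavy, which happens at most $128c_0H$ times in expectation.

The current head is exposed at most $c_0nH+H\le2c_0nH$ times in total. A head that starts light is either found with fewer than $n/2$ earlier exposures, or receives at least $n/4$ exposures while it is the head. The expected number of such heads that are found is at most $(2/n+4/n)\cdot2c_0nH=12c_0H$.

Altogether, the head advances at most $(256+384+12)c_0H<0.07H$ layers in expectation. It reaches the last layer with probability less than $0.07$.

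If it does not, condition also on all matchings beyond the layer following the head. The endpoint of the path is then uniform among at least $H^2/2$ vertices. Four candidates contain it with probability at most $8/H^2$.

The success probability is therefore at most $0.07+8/H^2+o(1)$, which is less than $2/3$ for large $d$. $\square$
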